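\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title{Taut foliations in surgeries on positive knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $r$-surgery on a non-trivial positive knot of genus $g$, fibered or not, carries a co-oriented taut foliation whenever $r<2g-1$, and that every non-trivial surgery on a homogeneous knot which is neither positive nor negative carries one.
\end{abstract}

\maketitle

\section{Introduction}
A codimension one foliation of a closed 3-manifold is called {\it taut} if each leaf meets a closed transversal.
For a knot $K\subset S^3$ and a rational number $r$, let $g(K)$ be the genus of $K$ and $S^3_r(K)$ the result of $r$-surgery.
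We call $K$ {\it positive} ({\it negative}) if some diagram of $K$ has only positive (negative) crossings.
If $K$ is non-trivial and positive and $r<2g(K)-1$, then $S^3_r(K)$ is not an L-space (see \cite{OS}).
The L-space conjecture (\cite{BGW}, \cite{J}) therefore predicts that it has a taut foliation if it is irreducible.
We confirm this prediction.

\begin{theorem}\label{main}
Let $K$ be a non-trivial positive knot. Then $S^3_r(K)$ carries a co-oriented taut foliation for every rational number $r<2g(K)-1$.
\end{theorem}

For arbitrary non-trivial knots, taut foliations were found by Gabai for $r=0$ (\cite{G3}) and by Li and Roberts for $r$ near $0$ (\cite{LR}).
Roberts' theorem on fibered knots covers $r<1$ for hyperbolic fibered positive knots (\cite{R2}).
Krishna obtained the range $r<2g(K)-1$ for positive 3-braids, and the range $r<g(K)+1$ for positive braid knots of genus at least two (\cite{K1}, \cite{K2}).
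The closest result is that of Nie, who reached $2g(K)-1$ for all positive braid knots (\cite{N}).
Positive braid knots are fibered, whereas Theorem \ref{main} needs neither a braid nor a fibration.
Torus knots show that its bound cannot be raised.

A diagram is {\it homogeneous} if in each block of its Seifert graph all crossings have the same sign (\cite{C}).
Alternating knots, positive knots and closures of homogeneous braids have such diagrams.

\begin{theorem}\label{mixed}
Let $K$ be a homogeneous knot which is neither positive nor negative. Then $S^3_r(K)$ carries a co-oriented taut foliation for every rational number $r$.
\end{theorem}

This conclusion was proved for many alternating knots by Roberts (\cite{R1}), and announced for all non-torus alternating knots by Delman and Roberts (see \cite{DR2}).
Other sufficient conditions are given in \cite{DR1}, \cite{DR2} and \cite{Sa}.

Li and Roberts conjectured that their interval of slopes can always be taken to contain $(-1,1)$.
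Our two theorems and their mirror images give more than this for homogeneous knots.

\begin{corollary}
If $K$ is a non-trivial homogeneous knot and $|r|<2g(K)-1$, then $S^3_r(K)$ carries a co-oriented taut foliation.
\end{corollary}

Our use of the orientation resembles an idea of Ozawa (\cite{O}).
He transfers the orientation of $K$ to arcs on a surface lying along the diagram, so that positivity makes all crossings count with the same sign, and then walks on the surface to accumulate linking number.
We transfer the orientation of $K$ to an ordering of the leaves of a foliation.
Walking along a leaf beside $K$, we gain one unit of linking number for each crossing and lose one for each Seifert circle.
The count imitates the extremal case of the Milnor--Wood inequality (\cite{W}).
The non-fibered parts of the exterior are handled by a variant of Gabai's disk decompositions (\cite{G2}), arranged so that no gain is lost.
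The intermediate slopes come from a theorem of Massoni (\cite{M}).

\section{Proof of Theorem \ref{main}}
Let $M$ be the exterior of $K$.
Give $\partial M$ coordinates $(\theta,t)\in(\R/\Z)^2$, where the $\theta$-circles are preferred longitudes oriented as $K$ and the $t$-circles are meridians linking $K$ positively.
We consider co-oriented $C^\infty$ foliations $\F$ of $M$ to which these meridians are positively transverse.
A leaf of $\F\cap\partial M$ lifts to a graph $t=t(\theta)$, and we put $\tau(\F)=\lim_{\theta\to\infty}t(\theta)/\theta$.
This does not depend on the leaf or on the orientation of $K$.
Two such foliations are {\it compatible} if every point of $M$ lies on a closed curve positively transverse to both.

Theorem \ref{main} is a consequence of the next two statements.

\begin{theorem}\label{pair}
Let $K$ be a non-trivial positive knot and $r$ a rational number. Then $M$ has compatible foliations $\F_-$, $\F_+$ with $\tau(\F_-)<r$ and $\tau(\F_+)\ge 2g(K)-1$.
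\end{theorem}

\begin{lemma}\label{between}
If the exterior of a knot $K$ has compatible foliations with $\tau(\F_-)<r<\tau(\F_+)$, then $S^3_r(K)$ carries a co-oriented taut foliation.
\end{lemma}

Lemma \ref{between} is an instance of the convexity studied by Massoni and Zung (\cite{MZ}).
We need it only for non-trivial $K$, and deduce it from two known results on a closed oriented 3-manifold $Y$.
\begin{enumerate}
\item[(ET)] If $Y\ne S^1\times S^2$, every co-oriented $C^\infty$ foliation of $Y$ is a $C^0$ limit of positive contact structures, and also of negative ones (\cite{ET}).
\item[(M)] If a volume preserving vector field on $Y$ is positively transverse to a positive and to a negative co-oriented contact structure, then $Y$ carries a co-oriented taut $C^0$ foliation (\cite{M}).
\end{enumerate}

\begin{proof}[Proof of Lemma \ref{between}]
Add a collar to $M$ and extend both foliations over it, transversely to the $t$-circles.
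For either foliation, let $t(\cdot)$ be the boundary leaf through $(\theta,t)$, and replace $t$ by the mean of $t(\cdot)$ over $[\theta,\theta+n]$.
This diffeomorphism of $\partial M$ is isotopic to the identity along the meridians.
It takes leaves to curves of slope $(t(\theta+n)-t(\theta))/n$, which tends uniformly to $\tau$.
So after isotopies in the collar, the slope on $\partial M$ is everywhere less than $r$ for $\F_-$, and greater than $r$ for $\F_+$.

Cover the original $M$ by finitely many solid tori foliated by closed curves positively transverse to both foliations.
By (ET) applied to the double of $M$, we approximate $\F_\pm$ by contact structures $\xi_\pm$, whose signs we may choose.
They keep the slope inequalities, and are positively transverse to these curves and to the $t$-circles of the collar.

Let $\rho$ be the radial coordinate of the surgery solid torus, with $\partial M=\{\rho=1\}$, and put $\phi=t-r\theta$.
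Near $\partial M$ each contact structure is the kernel of a form $\alpha=d\phi+a\,d\theta+b\,d\rho$, where $a>0$ for $\xi_-$ and $a<0$ for $\xi_+$.
In the coordinates $(\phi,\rho,\theta)$,
\[
\alpha\wedge d\alpha=(a_\rho-b_\theta+ab_\phi-ba_\phi)\,d\phi\wedge d\rho\wedge d\theta .
\]
Choose the signs in (ET) so that the bracket has the sign of $a$.
Then the two contact structures have opposite signs.

We extend them over the solid torus; suppose $a>0$, the other case being symmetric.
The bracket does not involve $b_\rho$.
Hence we can cut $b$ off to zero by a function of $\rho$ in a shell $1-\delta\le\rho\le1$, while adding to $a$ a function of $\rho$ with large positive derivative.
The derivative needed is independent of $\delta$, so $a$ changes by $O(\delta)$ and stays positive.
Continue inwards with $b=0$ and $a_\rho>0$, making $a$ a positive multiple of $\rho^2$ near the core.
The result is a contact form with $\alpha(\partial_t)=1$.

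Now each point of $S^3_r(K)$ lies on a closed curve positively transverse to both contact structures.
A thin tube around such a curve supports a divergence free vector field running along it.
A finite sum of these fields satisfies the hypothesis of (M).
\end{proof}

The rest of this section proves Theorem \ref{pair}.

Take a positive diagram of $K$ on a 2-sphere $S$ without nugatory crossings, with $c$ crossings and $s$ Seifert circles.
Let $F$ be the surface given by Seifert's algorithm, so that $c-s=-\chi(F)\ge 2g(K)-1$.
We use the following notation.

\begin{itemize}
\item $F$ consists of a round disk $D_C$ for each Seifert circle $C$ and a band for each crossing. A band is attached along two arcs, its {\it feet}. The orientation of $K$ gives each foot a {\it rear} end and a {\it front} end.
\item A crossing drawn with both strands pointing upwards joins a {\it left} circle to a {\it right} circle. By positivity, the over-strand runs from the rear end of the left foot to the front end of the right foot. The under-strand runs from the rear end of the right foot to the front end of the left foot.
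\item A {\it block} $B$ of the Seifert graph is 2-connected, has at least two edges, and lies in one complementary region of the Seifert circles. So a circle of $B$ is left at all its crossings in $B$, or right at all of them.
\item The {\it polygon} $P_{B,C}\subset D_C$ is the convex hull of the feet of $B$. Blocks on the same side of $C$ have disjoint polygons. The polygons and bands of $B$ form a surface $H_B\subset F$.
\item $N_B$ is the exterior in $S^3$ of a product neighborhood of $H_B$. We identify $\partial N_B=R^-\cup A\cup R^+$ with $\partial(H_B\times[0,1])$, where $A=\partial H_B\times[0,1]$ and $R^-=H_B\times 0$ lies on the positive side of $H_B$.
\end{itemize}

\begin{lemma}\label{stack}
There are intervals $J_B\subset(0,1)$ such that $M$, with its longitudes and meridians, is obtained from $F\times\R/\Z$ by replacing each $H_B\times J_B$ with $N_B$.
We may assume that $J_B$ lies above $J_{B'}$ whenever some circle is left for $B$ and right for $B'$.
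\end{lemma}

\begin{proof}
The complementary regions of the Seifert circles are the vertices of a tree whose edges are the circles.
The surface $F$ is an iterated Murasugi sum along this tree, and the summand of a region is a boundary connected sum of its surfaces $H_B$.

In a Murasugi sum $F_1\cup_D F_2$, replace $D$ by the complementary disk of the summing sphere.
This gives a second copy of the surface, which can be pushed off the first.
The two copies cut the exterior into the exterior of $F_1$ together with $(F_2-D)\times I$, and the exterior of $F_2$ together with $(F_1-D)\times I$ (compare \cite{St}, \cite{G1}).
By induction, the first assertion holds for some ordering of the regions.

We may interchange consecutive regions which are not adjacent, and move the highest region to the bottom.
These moves connect all orderings of the vertices of a tree, as in the proof that Coxeter elements are conjugate.
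Since a tree has no cycle, some ordering puts the region on the right of each circle above the region on its left.
\end{proof}

We first foliate the pieces $N_B$.
Choose a Seifert circle $C_0$ and a base point on it, away from the feet.
The {\it root} of a block is its circle nearest to $C_0$ in the Seifert graph.
Every other Seifert circle is a non-root circle of exactly one block, and will receive its base point from that block.

Fix a block $B$ whose root already has a base point.
We describe the case where the root is a left circle.
If it is a right circle, every construction for $B$ is to be made with the orientation of $K$ reversed.
This preserves positivity, interchanges left and right, and reverses $t$.
When we return to the original orientation, the forms constructed below change sign, the superscripts $\pm$ are interchanged, and a height $y$ becomes $1-y$.

Call the left circles of $B$ {\it black} and the right circles {\it white}.
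Then $B$ is a plane bipartite graph and $H_B$ is its checkerboard surface.
Each edge has a rear face and a front face.
If $x'$ follows $x$ around a vertex in the direction of $K$, the front face of $x$ is the rear face of $x'$.
Let $E_0$ be the face at the base point of the root.
By 2-connectedness the faces have a shelling $E_0,\dots,E_n$.
That is, for $0<i<n$, the boundary of $E_i$ is divided into two non-trivial paths: its intersection $\pi_i$ with the earlier faces, and its intersection $\pi'_i$ with the later faces.

Number the edges at a white vertex $x_1,\dots,x_k$ in the direction of $K$, so that the earliest face at this vertex lies between $x_k$ and $x_1$.
Call $x_k$ {\it terminal}.
We build connected subcomplexes $X_0\subset\dots\subset X_m=S$ as follows.
Add the closed faces $E_0,\dots,E_n$ in order.
After each face, take in turn the white vertices which have just appeared, and add their edges $x_2,\dots,x_{k-1}$, with endpoints, one at a time and in this order.
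Thus a terminal edge appears together with its front face, and any other edge appears before its front face.

Number the edges at a black vertex $y_1,\dots,y_l$ in the direction of $K$.
If the vertex first appears with a single edge, that edge is to be $y_1$.
If it first appears with a face, that face is to lie between $y_l$ and $y_1$.
In both cases $y_1$ is not terminal.
Put the base point of a non-root black circle immediately before $y_1$, and that of a white circle immediately after $x_k$.
On every circle of $B$, including the root, the numbering now starts at the base point.

Glue the polygons of $B$ along corresponding feet, rear end to rear end.
This gives a regular neighborhood $P$ of the graph in $S$, and a product neighborhood of $H_B$ is identified with $P\times[-1,1]$.
So $N_B$ consists of balls $V^+$ and $V^-$, above and below $S$, joined through the faces.

For $j<m$, choose a closed interval on the foot of each edge of $X_j$.
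It is to contain the rear (front) end exactly when the rear (front) face is in $X_j$, and to lie in the relative interior of the interval chosen for $j+1$.
Let $U_j\subset S$ be the union of the faces of $X_j$ and the convex hulls of these intervals in the polygons.
Since $U_j$ is connected, its complement consists of disks.
Pushing all these disks into $V^+$, we get disjoint proper disks in $N_B$, which we call {\it domes}.

Let $\psi$ be a smooth function on $S$ which is locally constant outside thin annuli around the curves $\partial U_j$, and which rises by $1$ across each annulus towards $U_j$, without critical points inside it.
The annuli meet the polygons in {\it risers}, and the remaining pieces are {\it treads}.
We take all of them convex.
A riser {\it starts} at a foot of $X_j$ and {\it ends} at the next foot of $X_j$ in the direction of $K$.
Each polygon has a highest tread, its {\it summit}.
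Any other tread lies at the bottom of exactly one riser, and we say that it starts where that riser starts.
Along a foot from rear to front, we first ascend the risers which end there, and then descend those which start there.
The latter exist exactly when the edge is not terminal.

Let $\psi_x$ be the restriction of $\psi$ to the foot of $x$, parametrized by $[0,1]$ from rear to front and extended by constants to $\R$.
Give the band of $x$ coordinates $(u,v)\in[0,1]^2$, where $u=0$ is the black foot and $v=0$ is the over-strand.
Seen from above, $H_B$ shows the positive sides of the black polygons and the negative sides of the white ones, separated by the over-strands.
Hence the form $d\psi$ on $P\times 1$, extended by zero over $\partial N_B$, is given on $R^\pm$ by the following forms $\beta^\pm$.
\begin{equation}\label{beta}
\begin{array}{c|ccc}
 & \text{black polygon} & \text{band of }x & \text{white polygon}\\ \hline
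\beta^- & d\psi & d(\psi_x(u+v)) & 0\\
\beta^+ & 0 & d(\psi_x(u-v)) & d\psi
\end{array}
\end{equation}
On $A$ it is the common restriction $\beta$ of $\beta^\pm$ to $\partial H_B$.

Cut $N_B$ along the domes.
The {\it roof} of a piece is the part of its boundary made of $R^+$ and of undersides of domes.

\begin{lemma}\label{balls}
Every piece is a ball whose roof is a single disk.
\end{lemma}

\begin{proof}
If there are $d$ domes, they cut $V^+$ into $d+1$ balls, and the $n+1$ faces lie in different ones.
So there are $d-n+1$ pieces, all balls, and each has a non-empty roof.
It suffices to show that the union of the roofs consists of $d-n+1$ disks.

In this union, each arc of $R^+$ on the boundary of a dome joins that dome to the white tread below the corresponding riser.
By (\ref{beta}), each band joins its black polygon to the tread at the rear end of its white foot.
For $x_1$ this tread is the summit.
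For $x_i$ with $i>1$, it is joined to the innermost dome over the rear face of $x_i$.
No tread contains two rear ends.
After collapsing the treads, we are left with $d-n$ isolated domes and a graph $\Gamma$.
The vertices of $\Gamma$ are the black vertices and $E_1,\dots,E_n$, and each edge $x_i$ with $i>1$ joins its rear face to its black end.

By Euler's formula, $\Gamma$ has one more vertex than it has edges.
We show by descending induction that $E_i,\dots,E_n$ and their black vertices lie in one component.
The face $E_n$ is joined to all its black vertices.
For $0<i<n$, orient $\partial E_i$ so that the edges with rear face $E_i$ run from white to black.
Then $E_i$ is joined to the successor of every white vertex of $\pi_i$.
These successors include all black vertices interior to $\pi_i$.
They also include a vertex of $\pi_i'$, namely the last vertex of $\pi_i$ or its successor.
This gives the inductive step.
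Hence $\Gamma$ is a tree.
\end{proof}

In the next lemma, $t\in[0,1]$ is the rescaled coordinate of $J_B$.

\begin{lemma}\label{form}
For $0<\e<1/10$, there is a nowhere zero closed 1-form $\omega$ on $N_B$ which equals $\beta^\pm+\e\,dt$ in collars of $R^\pm$ and restricts to $\beta+\e\,dt$ on $A$.
Any interior point of $N_B$ can be joined to any other by a path on which $\omega>0$.
\end{lemma}

\begin{proof}
Define $\omega$ near $\partial N_B$ as stated.
On the annulus around the boundary of a dome, normalize $\psi$ to run from $0$ to $1$.
The level curves of $\psi+\e t$ with values between $\e$ and $1$ are parallel circles.
Span them by parallel copies of the dome, and extend $\omega$ over the resulting slab with these disks as leaves.

What remains are the balls of Lemma \ref{balls}.
On the boundary of such a ball, $\omega$ has a primitive with values in $[0,\e]$.
It equals $\e$ exactly on the roof, equals $0$ on the corresponding surface made of $R^-$ and upper sides of slabs, and has no critical points in between.
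As the roof is a disk, the boundary consists of two disks in leaves and an annulus foliated by circles.
We fill the ball with parallel disks.

Within a slab or a ball, a positive path leads from any point to any point on a higher leaf.
Going up through the domes, we can get from any point to the bottom of the ball containing $V^-$, since this ball contains the part of $V^+$ above all domes.
Conversely, every dome lies over some face.
Going up from that face, we get from the ball containing $V^-$ to the ball directly beneath the dome, and then to the slab of the dome.
All balls and slabs are reached in this way.
\end{proof}

We now extend these foliations over $M$.
A {\it height system} consists of functions $\sigma^-<\sigma^+$ from each polygon to $(0,1)$, and an increasing diffeomorphism $f_x$ of $\R$ for each crossing $x$, with $f_x(y+1)=f_x(y)+1$.
We regard $f_x$ as converting heights over the left disk into heights over the right disk.
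We require the following.

\begin{enumerate}
\item[(H1)] Locally $\sigma^\pm=\gamma\circ\psi^\pm$, where $d\psi^\pm=\beta^\pm$, and $\gamma$ is smooth with $\gamma'>0$ and with $\gamma'=1$ near the values of $\psi^\pm$ on treads.
\item[(H2)] If $C$ is left for $B$ and right for $B'$, then $\sigma^+_{B'}<\sigma^-_B$ on $P_{B,C}\cap P_{B',C}$.
\item[(H3)] $f_x$ takes the values of $\sigma^\pm$ at the front end of the left foot to those at the rear end of the right foot, and is a translation near them.
\end{enumerate}
By (H3), $\sigma^\pm$ extend over the band of $x$, constant along the level sets of a primitive of $\beta^\pm$.
The last requirement is this.
\begin{enumerate}
\item[(H4)] $\sigma^+-1<\sigma^-$ over each band.
\end{enumerate}
By (\ref{beta}), condition (H4) holds if
\begin{equation}\label{band}
f_x^{-1}(\sigma^+(z'))-1<\sigma^-(z)\qquad\text{for }0\le z'\le z\le1,
\end{equation}
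where $\sigma^-$ is read on the left foot and $\sigma^+$ on the right foot.

\begin{lemma}\label{system}
A height system gives a foliation of $M$ which agrees with $\ker\omega$ on each $N_B$.
Any two foliations obtained in this way from the same forms $\omega$ are compatible.
\end{lemma}

\begin{proof}
Remove the sets $H_B\times(J_B+\Z)$ from $F\times\R$.
Over each disk $D_C$ we define on the remainder a {\it height} $y$, with $\partial y/\partial t>0$ and with $y-t$ periodic.
In the rescaled coordinate of $J_B$, put $y=\gamma(\psi^-+\e t)$ near $R^-$, and $y=\gamma(\psi^++\e(t-1))$ near $R^+$.
Along a chord bounding $P_{B,C}$, let $y$ be a function of $t$ rising from $\sigma^-$ to $\sigma^+$.
By (H2), and since $0<\sigma^-<\sigma^+<1$, these values are correctly ordered on each vertical line.
So $y$ extends by a partition of unity.
By (H3) and (H4), it extends in the same way over the band of $x$, agreeing with $y$ at the left foot and with $f_x^{-1}(y)$ at the right foot.
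The level sets of $y$ fit smoothly with the leaves of the forms $\omega$.

Outside the pieces $N_B$, vertical segments are positively transverse to every such foliation.
By Lemma \ref{form}, the segments over a point of $F$ can be joined into a closed positive transversal by paths in the $N_B$.
The same lemma gives closed transversals through the interior points of $N_B$.
\end{proof}

A leaf on $\partial M$ has constant height while it is outside the pieces $N_B$, and follows $\ker(\beta+\e\,dt)$ inside them.
So it can cross $N_B$ only at a riser on an over-strand.
It crosses upwards while $\psi$ falls by $\e$, and downwards while $\psi$ rises by $\e$.

\begin{lemma}\label{low}
If $\e$ is small enough, some height system gives a foliation $\F_-$ with $\tau(\F_-)<r$.
\end{lemma}

\begin{proof}
Choose $\sigma^\pm$ with values in $(1/2,1)$ on left polygons and in $(0,1/2)$ on right polygons, and choose every $f_x$ to fix $0$.
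Then (H2) and (H4) are automatic.
We change this system at one crossing.

Take a block $B$; reversing $K$ if necessary, we assume that its root is left.
Let $x$ be an edge with rear face $E_n$, and let $J$ be the first riser met along its foot.
All edges of $E_n$ lie in $X_{m-1}$, so the black tread behind $J$ is adjacent to no other riser.
We may thus assume that $\sigma^-$ takes its minimum $a$ on the black polygon only there.
Choose $a<a'<a''$ with $\sigma^->a''$ on the foot beyond $J$.
Choose a new $f_x$ so that $f_x(1+a')$ is the value of $\sigma^+$ at the top of $J$, and $f_x(1+a'')=1$.
This is consistent with (H3).

Put $U=\sigma^-$ and $L=f_x^{-1}(\sigma^+)-1$.
Then $L<a''$ on the whole foot.
On $J$, regard $U$ and $L$ as functions of $\psi\in[0,1]$.
There $U$ rises from $a$ to more than $a''$, and $L$ rises from a negative number to $a'$.
So we can choose the two functions $\gamma$ such that $L<U$ on $J$ and
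\[
L(\psi)=U(\psi-\e)\qquad\text{for }1/3\le\psi\le2/3 .
\]
Now (\ref{band}) holds: beyond $J$ because $L<a''<U$, and otherwise by monotonicity.

Over the middle third of $J$, a boundary leaf descends one full turn each time $\psi$ rises by $2\e$.
Over the rest of $J$ it can cross $N_B$ only downwards, and beyond $J$ it cannot cross the leaves at the heights $a''+\Z$.
The holonomy along the under-strand of $x$ takes a point of $(0,1)$ into $(0,1)$.
Along the two remaining arcs of $\partial F$, the holonomy fixes the height $0$.
Therefore $\tau(\F_-)+1/(6\e)$ is bounded above independently of $\e$.
\end{proof}

For $\F_+$ we take the heights from the orientation of $K$.
On each Seifert circle $C$, choose disjoint intervals $I_C(x)=[l_C(x),h_C(x)]\subset(0,1)$, one for each crossing $x$ on $C$, from all blocks.
They are to descend as we go around $C$ from its base point.
Give the treads of a block the following values, in the interiors of the intervals named.

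\begin{itemize}
\item At a black vertex $b$: $\sigma^-$ lies above $I_b(y_1)$ on the summit, and in $I_b(y_i)$ on a tread starting at $y_i$. The constant $\sigma^+$ lies above all these values.
\item At a white vertex $w$: $\sigma^+$ lies in $I_w(x_1)$ on the summit, and in $I_w(x_{i+1})$ on a tread starting at $x_i$. The constant $\sigma^-$ lies in $I_w(x_k)$, below all these values.
\end{itemize}
As we descend from the summit, the starting feet move forward in the numbering, or stay the same.
This is because $y_1$, and likewise $x_1$ and $x_k$, are present as soon as their vertex is.
So the values can be chosen to decrease, as (H1) demands.

Let $x$ join a black vertex $b$ to a white vertex $w$, and omit $x$ from $I$, $l$ and $h$.
Choose $f_x$ so that
\begin{equation}\label{f}
f_x(h_b)=l_w,\qquad f_x(l_b+1)=h_w,
\end{equation}
and so that $f_x(1)$ exceeds all tread values of the block in $I_w$.
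This is consistent with (H3), for the following reasons.
At the rear end of the white foot, $\sigma^+$ lies in $I_w$, while on the black polygon it lies in $(h_b,1)$.
If $x$ is not terminal, then $\sigma^-$ lies in $I_b$ at the front end of the black foot, and in $(h_w-1,l_w)$ on the white polygon.
If $x$ is terminal, these two values lie in $(h_b,1)$ and in $I_w$, each below the corresponding value of $\sigma^+$.

If $x$ is not terminal, consider the first riser starting at $x$, in both polygons.
There $\sigma^-$ falls through $h_b$ and $\sigma^+$ falls through $l_w$.
We choose the functions $\gamma$ so that, for some $\psi_0$,
\begin{equation}\label{pass}
\sigma^-=h_b\ \text{ at }\psi=\psi_0,\qquad \sigma^+=l_w\ \text{ at }\psi=\psi_0-\e .
\end{equation}
A riser starts at only one foot, so these choices do not conflict.

\begin{lemma}\label{high}
These data form a height system.
\end{lemma}

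\begin{proof}
We check (\ref{band}).
If $x$ is not terminal, then $\sigma^+<f_x(1)$ on its white foot, so $f_x^{-1}(\sigma^+)-1<0<\sigma^-$.
If $x$ is terminal, then $x\ne y_1$ and no riser starts at $x$, so $\sigma^->h_b$ on its black foot.
On the other hand, $\sigma^+<1<l_w+1$ gives $f_x^{-1}(\sigma^+)-1<h_b$.

It remains to check (H2).
Call a foot of $B$ on a non-root circle $C$ {\it exceptional} if $C$ is left and the foot is the first one on $C$, or if $C$ is right and the foot is the last one on $C$.
Let a tread or riser $T\subset P_{B,C}$ meet the non-exceptional foot of a crossing $x$.
We claim that on $T$
\begin{equation}\label{T}
\sigma^->l_C(x)\ \text{ if $C$ is left},\qquad \sigma^+<h_C(x)\ \text{ if $C$ is right}.
\end{equation}
The claim is unchanged by reversing $K$, so we may assume that the root is left.
A black tread starting at $y_i$ meets only feet $y_j$ with $j\ge i$, and possibly $y_1$.
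The last possibility needs a riser running from a later foot to $y_1$, and there is none at the root, where $E_0\subset X_0$.
A white tread starting at $x_i$ meets only the feet $x_i$, $x_{i+1}$ and $x_k$.
The claim is clear for summits, and a riser meets only feet which both adjacent treads meet.
This proves (\ref{T}).

Let $C$ be left for $B$ and right for $B'$, and suppose that treads or risers $T\subset P_{B,C}$ and $T'\subset P_{B',C}$ intersect.
Each is the convex hull of its points on feet.
So there are four such points which alternate between $T$ and $T'$ around $C$.
The circle $C$ is the root of at least one of the two blocks.
Hence, counting from the base point, some non-exceptional foot $x$ met by $T$ precedes some non-exceptional foot $x'$ met by $T'$.
By (\ref{T}), on $T\cap T'$ we have
$\sigma^+_{B'}<h_C(x')<l_C(x)<\sigma^-_B$.
\end{proof}

Let $\F_+$ be the resulting foliation.
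Put $\mathrm{in}_C(x)=h_C(x)$, except that $\mathrm{in}_C(x)=1$ for the first crossing on $C$.
Put $\mathrm{out}_C(x)=l_C(x)$, except that $\mathrm{out}_C(x)=0$ for the last crossing on $C$.

\begin{lemma}\label{gain}
Suppose that $K$ passes through $x$ from $C$ to $C'$, and that a boundary leaf of $\F_+$ enters at height $\mathrm{in}_C(x)$.
It leaves at height at least $\mathrm{out}_{C'}(x)$ along the over-strand, and at least $\mathrm{out}_{C'}(x)+1$ along the under-strand.
\end{lemma}

\begin{proof}
Holonomy maps are increasing, so the statement is unchanged by reversing $K$ and replacing $y$ with $1-y$.
Assume then that the root of the block is left.

Along the under-strand, the leaf at height $h_w$ lies between $\sigma^+$ and $\sigma^-+1$.
It stays outside $N_B$, and arrives at height $l_b+1$ by (\ref{f}).

Along the over-strand, suppose first that $x$ is the first crossing on $b$.
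Then $x=y_1$ is not terminal.
The leaf at height $1$ lies between $f_x^{-1}(\sigma^+)$ and $\sigma^-+1$ throughout, and arrives at height $f_x(1)>l_w$.

Otherwise $x\ne y_1$ or $b$ is the root.
In either case $\sigma^->h_b$ on the foot until we reach a riser starting at $x$.
As $f_x^{-1}(\sigma^+)-1<h_b$, the leaf at height $h_b$ stays outside $N_B$ until then.
If $x$ is terminal, there is no such riser, and the leaf arrives at height $f_x(h_b)=l_w$.
If not, then by (\ref{pass}) it enters $N_B$ at $\psi_0$ and comes out at height $l_w$ over the white disk.
From there on it lies between $\sigma^+$ and $\sigma^-+1$, and so it keeps this height.
\end{proof}

Finally we walk once around $K$.
If $x'$ follows $x$ on a Seifert circle $C$, then $\mathrm{out}_C(x)\ge\mathrm{in}_C(x')$, unless the base point lies between them.
In that case $\mathrm{out}_C(x)=\mathrm{in}_C(x')-1$.
The knot runs through $c$ under-strands and passes $s$ base points.
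By Lemma \ref{gain}, some boundary leaf rises by at least $c-s$ in one circuit.
Hence $\tau(\F_+)\ge c-s\ge 2g(K)-1$.

Take $\e$ as in Lemma \ref{low}, and use the same forms $\omega$ for $\F_-$ and $\F_+$.
They are compatible by Lemma \ref{system}.
Theorem \ref{pair} is proved, and with it Theorem \ref{main}.

\section{Proof of Theorem \ref{mixed}}
Take a homogeneous diagram of $K$.
Removing a nugatory crossing does not affect the signs in the other blocks, so we may assume that there are none.
Since $K$ is neither positive nor negative, there are blocks of both signs.
We define $F$, the left and right circles, $H_B$ and $N_B$ as in Section 2.
Lemma \ref{stack} does not involve the signs of crossings, and remains true.

For a positive block, we choose any left circle as root and any base point on it, and take the form $\omega$ of Lemma \ref{form}.
For a negative block $B$, reflection in $S$ identifies $N_B$ with the manifold of a positive block, interchanging $R^-$ and $R^+$.
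We give $N_B$ the negative of the form pulled back from that manifold.
It again has both properties of Lemma \ref{form}, where $\beta^-$ and $\beta^+$ are now the negatives of the forms $\beta^+$ and $\beta^-$ of (\ref{beta}).
Height systems are defined by (H1)--(H4) as before, and the proof of Lemma \ref{system} is unchanged.

\begin{lemma}\label{both}
For every rational number $r$, there are compatible foliations of $M$ with $\tau(\F_-)<r<\tau(\F_+)$.
\end{lemma}

\begin{proof}
The height system at the beginning of the proof of Lemma \ref{low} exists for blocks of either sign.
That proof changes it at one crossing of one positive block, and uses nothing about the other bands except that they preserve the height $0$.
So it gives $\F_-$, with $\tau(\F_-)\to-\infty$ as $\e\to0$.
The change keeps the functions $\sigma^\pm$ within their halves of $(0,1)$, whichever halves these are.
We can therefore make it at a negative block instead, with all heights reversed.
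This gives $\F_+$, with $\tau(\F_+)\to+\infty$ as $\e\to0$.
Take the same small $\e$ for both, and apply Lemma \ref{system}.
\end{proof}

Lemmas \ref{both} and \ref{between} now give Theorem \ref{mixed}.

\end{document}
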